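\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\upshape(\roman*)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
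\newcommand{\Vbar}{\overline V}\newcommand{\chibar}{\overline\chi}
\newcommand{\LL}{\overline L^{\otimes}}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\val}{val}

\title{Direct sum decompositions of modular representations of $\GL_n(K)$ in the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite unramified extension of $\Q_p$, let $\pi$ be the smooth representation of $\GL_n(K)$ on a Hecke eigenspace in the mod $p$ cohomology of a Harris--Taylor Shimura variety, and let $\rhobar$ be the associated representation of $\Gal(\overline K/K)$. Under Taylor--Wiles hypotheses, we attach an endomorphism of $\pi$ to every endomorphism of $\rhobar$. When $\rhobar$ is a direct sum and $\pi$ has a Fontaine--Laffaille weight, we deduce that $\pi$ has one nonzero direct summand for each of the constituents conjectured by Breuil, Herzig, Hu, Morra and Schraen. In particular, for semisimple $\rhobar$ of any dimension $n$, the length of $\pi$ is at least the conjectured one.
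\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preamble}

Let $p$ be a prime and $K$ the unramified extension of $\Q_p$ of degree $f$. The mod $p$ Langlands correspondence for $\GL_2(\Q_p)$ sends a generic sum of two Galois characters to a sum of two principal series. For larger groups the only candidates for a correspondence are the representations $\pi$ of $\GL_n(K)$ carried by Hecke eigenspaces in mod $p$ cohomology. One expects that $\pi$ still breaks up when the local Galois representation $\rhobar$ does, but into many more pieces, most of which are not principal series.

For $n=2$ and $\rhobar$ split and generic, the constructions of \cite{BP} suggest $f+1$ pieces. In the multiplicity one case, \cite{BHHMS2} splits off two principal series and proves that the length is $3$ when $f=2$, and \cite{BHHMS3} proves that the length lies between $3$ and $f+1$ when $f\geq2$. Finite length was extended to higher multiplicity in \cite{Ber}, and to all $p$-adic fields in \cite{DLLM}, which builds on \cite{So} and \cite{Zh}. These methods bound the length from above. For $n\geq3$, the constituents that have been constructed come from ordinary parts, as in \cite{BH}.

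The difficulty in producing more pieces is that supersingular representations are not classified, so one cannot write down a candidate and look for it in $\pi$. The categorical conjectures of \cite{EGH} suggest another way: the centralizer of $\rhobar$ should act on $\pi$, and the pieces should be its weight spaces. No such action is visible on cohomology, since the global Galois representation is irreducible. In this article we construct its infinitesimal form.

\subsection{The conjecture}\label{conj}

Suppose that $\rhobar=\rhobar_1\oplus\dots\oplus\rhobar_s$ with $\dim\rhobar_i=n_i\geq1$. Let $Z_M\cong\mathbb G_m^s$ be the center of $M=\prod_i\GL_{n_i}$. Following \cite{BHHMS2}, consider the algebraic representation
\[
\LL=\Big(\bigotimes_{i=1}^{n-1}{\bigwedge}^{\!i}\,\mathrm{Std}\Big)^{\otimes f}
\]
of $\GL_n$, and let $\cW\subset\Z^s$ be the set of characters of $Z_M$ that occur in it.

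Assume that the $\rhobar_i$ are irreducible and generic. The main conjecture of \cite{BHHMS2} (Conjectures 1.2.2 and 2.5.1, see Example 1.2.3(ii)) then says that $\pi$ is a multiple of a direct sum of irreducible representations indexed by $\cW$, each induced from a supersingular representation of a specified Levi subgroup. It is stated there for definite unitary groups, with the expectation that other global settings give the same representations.

\begin{ex}
If $\rhobar$ is a sum of characters, then $|\cW|=\sum f^{\#\mathrm{edges}}$, the sum being over all forests on $n$ labelled vertices \cite{St}. This is $f+1$ for $n=2$ and $3f^2+3f+1$ for $n=3$. For $K=\Q_p$ and $n=2,3,4,5$ it is $2,7,38,291$. It is always at least $f^{n-1}n^{n-2}$, whereas only $n!$ of the conjectured constituents are principal series.
\end{ex}

\subsection{Results}\label{results}

We work with the compact unitary Shimura varieties of \cite{HT}, over a CM field $F$ which is Galois over $\Q$ and unramified at $p>\max(5,n+2)$. Let $\F$ be a large finite field of characteristic $p$, let $v\mid p$ be a place of $F$, and put $K=F_v$ and $G=\GL_n(K)$. Let $\rbar:\Gal(\overline F/F)\to\GL_n(\F)$ be automorphic, let $\rhobar$ be its restriction at $v$, and let $\pi\neq0$ be the representation of $G$ on its multiplicity space in the cohomology with infinite level at $v$. The precise setting is in \S\ref{setting}. We assume:
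\begin{enumerate}
\item the image of $\rbar$ in $\PGL_n(\F)$ lies between $\PSL_n(\F_0)$ and $\PGL_n(\F_0)$ for some subfield $\F_0\subset\F$;
\item $\Hom_{\Gal(\overline F_w/F_w)}(\rbar,\rbar(1))=0$ at every bad place $w$, including those above $p$;
\item the coefficients at the $p$-adic places other than $v$ are Fontaine--Laffaille weights.
\end{enumerate}
Condition (ii) says that the local deformation problems are unobstructed. We make no multiplicity one assumption.

First order deformations of $\rbar$ give self-extensions of $\pi$, and we will see that this defines a linear map
\[
\kappa:H^1(K,\ad^0\rhobar)\longrightarrow\Ext^1_G(\pi,\pi).
\]

\begin{thm}[Theorem \ref{operators}]\label{A}
There is a linear map $X\mapsto\nabla_X$ from $\End_{\Gal(\overline K/K)}(\rhobar)$ to $\End_G(\pi)$ such that
\[
\nabla_X\circ\kappa(t)-\kappa(t)\circ\nabla_X=\kappa([X,t])\qquad\text{for all }t\in H^1(K,\ad^0\rhobar).
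\]
\end{thm}

Our main result describes the generalized eigenspaces of these operators. The $\rhobar_i$ need not be irreducible.

\begin{thm}[Theorem \ref{main}]\label{B}
Suppose that $\rhobar=\rhobar_1\oplus\dots\oplus\rhobar_s$, that $p>fn^2/4$, and that $\pi$ contains a Fontaine--Laffaille weight of $\GL_n(\cO_K)$. After a finite extension of $\F$, there is a decomposition of $G$-representations
\[
\pi=\pi'\oplus\bigoplus_{\lambda\in\cW}\pi_\lambda
\]
in which every $\pi_\lambda$ is nonzero, of Gelfand--Kirillov dimension $fn(n-1)/2$. If $\lambda,\lambda'\in\cW$ differ by a root, there is a nonsplit extension between $\pi_\lambda$ and $\pi_{\lambda'}$ in at least one direction.
\end{thm}

The condition on weights holds when $\rbar$ comes from a form of small weight and of level prime to $p$. The weight part of Serre's conjecture predicts it for all sufficiently generic semisimple $\rhobar$.

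\begin{cor}
Under these hypotheses $\pi$ has length at least $|\cW|$. For semisimple $\rhobar$, this is the number of distinct constituents conjectured in \cite{BHHMS2}.
\end{cor}

For instance, if $\rhobar$ is a sum of characters, then $\pi$ has at least $19$ nonzero direct summands for $\GL_3(\Q_{p^2})$ and at least $38$ for $\GL_4(\Q_p)$.

\begin{rem}
This proves the existence half of the conjectured decomposition. We do not prove that $\pi'=0$, that the $\pi_\lambda$ are isotypic semisimple, or that they are induced from the conjectured Levi subgroups. The theorem gives nothing for indecomposable $\rhobar$. The proof uses the Galois action on cohomology, so it does not apply directly to definite unitary groups.
\end{rem}

We now sketch the proofs. After localization, the cohomology $H$ of the Shimura variety lives in one degree, so cup product with the Chern class of the canonical bundle is zero on it. This cup product is however a morphism of complexes, and as such it is a class
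\[
c\in\Ext^2(H,H(1)),
\]
equivariant for the Galois group and for $G$. We call it the Lefschetz class. Restricted to the decomposition group at $v$ and to the Hecke eigenspace, it has a component in $H^2(K,\ad\rhobar(1))\otimes\End_G(\pi)$. By Tate duality this is the map $X\mapsto\nabla_X$. The next component is a map $\gamma$ from $H^1(K,\ad\rhobar)$ to an $\Ext^1$ group, and a formal argument gives $[\nabla_X,\kappa(t)]=\pm\gamma([X,t])$.

The main point is that $\gamma$ is a nonzero multiple of $\kappa$. We extend $t$ to a global class ramified at Taylor--Wiles primes, and use that the local invariants of $\tr(t\cup c)$ add up to zero. At a Taylor--Wiles prime the cohomology comes from the ordinary locus, by \cite{CS} and \cite{Kos}. There the canonical bundle is trivial and $c$ is an explicit Kummer class. Local class field theory then shows that these primes contribute $\pm2n\,\kappa(t)$.

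To deduce Theorem \ref{B}, we choose classes $t_1,\dots,t_k$ which are eigenvectors for $Z_M$ and are transverse to the Fontaine--Laffaille locus. All products of distinct $\kappa(t_j)$ are nonzero, and their weights fill out a translate of $\cW$.

Both steps need completed homology to be flat over the deformation ring. By \cite{GN} this follows from a bound on the Gelfand--Kirillov dimension of $\pi$, obtained in \cite{BHHMS1} for generic $\rhobar$ of dimension $2$. We prove the bound that we need in \S\ref{flatsec}. The idea of deriving such bounds from infinitesimal characters is due to Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS1}, \cite{DPS2}, and Sorgdrager \cite{So} used it to get the sharp bound for $\GL_2$. We combine it with an argument of Laumon \cite{La} on nilpotent Higgs fields.

The reciprocity argument is related to Flach's classes \cite{Fl}, which Mazur organized into a derivation of the Hecke algebra (see \cite{We}), and to Venkatesh's reciprocity law for derived Hecke operators \cite{Ve}. We use no result from these papers.

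\subsection{Notation}

We put $d=fn(n-1)/2$, $\cO=W(\F)$, $K_0=\GL_n(\cO_K)$, $K_1=1+pM_n(\cO_K)$ and $Z_1=1+p\cO_K$. A Serre weight is \emph{Fontaine--Laffaille} if its highest weight $(\lambda_{\tau,i})$ satisfies $\lambda_{\tau,1}-\lambda_{\tau,n}\leq p-n-1$ for every embedding $\tau$. We write $(-)^\vee$ for Pontryagin duality. The Gelfand--Kirillov dimension of $\pi$ is the dimension of the support of $\gr(\pi^\vee)$ over the polynomial ring $\gr\F\bb{K_1}$. For a place $w$ of $F$, we write $\Gamma_w$ for the absolute Galois group of $F_w$, $\Art_w$ for the reciprocity map, and $\inv_w:H^2(\Gamma_w,\F(1))\to\F$ for the invariant map. Derived categories and $\Ext$ groups are those of smooth representations over $\F$.

\section{Completed cohomology and flatness}\label{flatsec}

We describe the global setting and prove that completed homology is flat over the deformation ring (Theorem \ref{flat}).

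\subsection{Global setting}\label{setting}

We define the representation $\pi$.

Let $F=EF^+$ be Galois over $\Q$, with $E$ imaginary quadratic and $F^+$ totally real. Let $n\geq2$, and let $p>\max(5,n+2)$ be unramified in $F$ and split in $E$. Let $\bG$ be a unitary similitude group as in \cite[\S I.7]{HT}. It is attached to a division algebra of dimension $n^2$ over $F$, which we assume split above $p$, and it has signature $(1,n-1)$ at one infinite place and $(0,n)$ at the others. Its Shimura varieties are smooth and projective of dimension $n-1$ over $F$. Let $Z$ be the center of $\bG$. The group $G=\GL_n(F_v)$ is a direct factor of $\bG(\Q_p)=\Q_p^\times\times\prod_w\GL_n(F_w)$.

Let $\Sigma$ be a finite set of primes containing $p$ and all primes at which $F$ or the PEL datum is ramified. The bad places are those above $\Sigma$. For a finite set $Q$ of primes outside $\Sigma$, let $\mathcal X_Q$ be the limit of the Shimura varieties over all levels at $\Sigma\cup Q$, with a fixed hyperspecial level elsewhere. We write $H^i(\mathcal X_Q)$ for its geometric \'etale cohomology with coefficients in $\F$.

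Fix a compact open subgroup $U^v$ of the factor of $\bG(\Q_\Sigma)$ complementary to $G$, maximal at $p$. Fix a tensor product $\sigma^v$ of Fontaine--Laffaille weights at the $p$-adic places $w\neq v$, and a smooth character $\zeta:Z(\A^\infty)/Z(\Q)\to\F^\times$. Let $\cU$ be the profinite group of automorphisms of $\mathcal X_Q$ generated by $U^v$ and $Z(\A^\infty)$. We assume that $\sigma^v\otimes\zeta$ is a representation of $\cU$ when $Q=\emptyset$.

Let $\m$ be a maximal ideal of the spherical Hecke algebra at the totally split primes outside $\Sigma\cup Q$. Let $\rbar$ be its Galois representation, so that $\rbar^c\cong\rbar^\vee(1-n)$. The representation $\Vbar$ that occurs in cohomology is a twist of $\rbar$ or of its dual, according to conventions. In either case we identify the Lie algebras $\g=\End(\Vbar)$ and $\ad\rbar$. We set
\[
\pi=\Hom_{\Gal(\overline F/F)\times\cU}\big(\Vbar\otimes\sigma^v\otimes\zeta,\ H^{n-1}(\mathcal X_\emptyset)[\m]\big).
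\]
From now on we assume that $\pi\neq0$ and that (i) and (ii) of \S\ref{results} hold. By Tate duality, (ii) means
\begin{equation}\label{unobstructed}
H^2(\Gamma_w,\g)=0=H^0(\Gamma_w,\g(1))\qquad\text{for all }w\mid\Sigma.
\end{equation}

\subsection{Taylor--Wiles primes}\label{TW}

We collect the standard facts that we need about auxiliary levels.

The polarization extends $\ad^0\rbar$ to a representation of $\Gal(\overline F/F^+)$ \cite[\S2.1]{CHT}. Let $\Gamma^+_\Sigma$ be the Galois group of the maximal extension of $F^+$ unramified outside $\Sigma$ and infinity.

\begin{lem}\label{primes}
For each $N\geq1$ there is a set $Q$ of primes outside $\Sigma$, of cardinality independent of $N$, with the following properties.
\begin{enumerate}
\item Each $\ell\in Q$ is totally split in $F$ and congruent to $1$ modulo $p^N$, and $\rbar(\mathrm{Frob}_w)$ has $n$ distinct eigenvalues in $\F$ for every $w\mid\ell$.
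\item For $W=\ad^0\rbar$ and $W=\ad^0\rbar(1)$, the map $H^1(\Gamma^+_\Sigma,W)\to\bigoplus_{w\mid Q}H^1(\Gamma_w,W)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be the compositum of $F(\mu_{p^N})$ and of the fields cut out by the projectivizations of the $\Gal(F/\Q)$-conjugates of $\rbar$. The commutator subgroup $\Delta$ of $\Gal(L/F)$ is a subdirect product of copies of the simple group $\PSL_n(\F_0)$. It is therefore a product of such groups, and each conjugate of $\rbar$ factors through an automorphism of one factor. Choose $\tau\in\Delta$ whose components are all diagonal with distinct entries. Automorphisms of $\PSL_n(\F_0)$ preserve this property up to conjugacy, so a prime with Frobenius $\tau$ satisfies (i).

We have $W^\Delta=0$, and $H^1(\Delta,W)=0$ by \cite{CPS} and the K\"unneth formula. Hence a nonzero class $\psi\in H^1(\Gamma_\Sigma^+,W)$ stays nonzero over $L$, where its values span the irreducible module $W$. Since $(\tau-1)W\neq W$, some lift $\tilde\tau$ of $\tau$ satisfies $\psi(\tilde\tau)\notin(\tau-1)W$. Chebotarev's theorem gives a prime as in (i) at which $\psi$ is nonzero. We repeat this, and add primes if necessary to reach a fixed cardinality.
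\end{proof}

Let $Q$ be such a set, or the empty set. Let $R_Q$ be the universal deformation ring of $\rbar$ \emph{in characteristic $p$}, for polarized deformations with constant determinant and multiplier which are unramified outside $\Sigma\cup Q$ and Fontaine--Laffaille at the $p$-adic places other than $v,v^c$. Its tangent space $\ft_Q$ is a Selmer group in $H^1(\Gamma^+_{\Sigma\cup Q},\ad^0\rbar)$.

Let $T_Q=\prod_{\ell\in Q}T(\Q_\ell)$, where $T$ is the diagonal torus of the split group $\bG_{\Q_\ell}$. Let $\Delta_Q$ be the $p$-part of $\prod_\ell(T/Z)(\F_\ell)$. It has rank $q=(n-1)[F^+:\Q]|Q|$. Above $Q$ the universal deformation is a sum of characters. Once these are ordered, they define together with $\zeta$ a character
\[
\chi:T_Q\longrightarrow R_Q^\times.
\]
Its reduction $\chibar$ is unramified and $\chi/\chibar$ is trivial on the center. If $\mathfrak a_Q$ is the augmentation ideal of $\F[\Delta_Q]$, then $R_Q/\mathfrak a_Q=R_\emptyset$.

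For $Q$ as in Lemma \ref{primes}, Poitou--Tate duality, (\ref{unobstructed}), \cite[Cor.2.4.3]{CHT} and the sign computed in \cite{BeCh} give the following.
\begin{enumerate}[label=(T\arabic*)]
\item The dimension of $\ft_Q$ is $g=q+f(n^2-1)-d$.
\item Every class in $H^1(K,\ad^0\rhobar)$ extends to an element of $\ft_Q$ which is trivial at all bad places other than $v,v^c$.
\item The elements $\chi(x)-\chibar(x)$, for $x\in T_Q$, generate the maximal ideal of $R_Q$.
\end{enumerate}
Here (T1) and (T2) use Lemma \ref{primes}(ii) for $\ad^0\rbar(1)$, and (T3) uses it for $\ad^0\rbar$.

For a smooth representation of $\bG(\Q_\ell)$, let $J_\ell$ denote its Jacquet module for the Borel subgroup, localized at the maximal ideal of $\F[T(\Q_\ell)]$ given by $\chibar$. This is an exact functor. Let $J$ be the composite of the $J_\ell$ for $\ell\in Q$. Modulus characters are trivial, because $\ell\equiv1\bmod p$.

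The Iwahori--Hecke algebra at $\ell$ is the group algebra of the extended affine Weyl group. The finite Weyl group has order prime to $p$ and acts freely on the orbit of $\chibar$. Moreover, the invariants of a smooth representation under the pro-$\ell$ Iwahori subgroup are those of its Jacquet module under the pro-$\ell$ part of $T(\Z_\ell)$. Applying this to an injective resolution of a bounded below complex $C$, we get
\begin{equation}\label{iwahori}
R\Gamma(T(\Z_\ell),J_\ell C)\cong R\Gamma(\bG(\Z_\ell),C)\otimes_{\mathcal H_\ell}\F[X_*(T)]_{\chibar},
\end{equation}
where $\mathcal H_\ell$ is the spherical Hecke algebra. As $T(\Z_\ell)$ acts on $J_\ell C$ through a $p$-group, $J_\ell C$ vanishes if the right-hand side does.

\begin{prop}\label{standard}\
\begin{enumerate}
\item We have $JH^i(\mathcal X_Q)_\m=0$ for $i\neq n-1$. If $Q\neq\emptyset$, this holds without localizing at $\m$. The $\cU$-representation $JH^{n-1}(\mathcal X_Q)_\m$ is injective.
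\item Put $H_Q=\Hom_\cU(\sigma^v\otimes\zeta,JH^{n-1}(\mathcal X_Q)_\m)$. Then $H_Q=V\otimes_{R_Q}S_Q$, where $V$ is the deformation of $\Vbar$ given by the universal deformation of $\rbar$, and $S_Q$ is an $R_Q[G]$-module on which $T_Q$ acts through $\chi$.
\item The module $S_Q^\vee$ is finite projective over $\F\bb{\Delta_Q\times K_0/Z_1}$, and $S_Q^{\Delta_Q}=S_\emptyset$. In particular $S_Q[\m_{R_Q}]=\pi$.
\item If $\sigma$ is a Fontaine--Laffaille weight, then $R_Q$ acts on $\Hom_{K_0}(\sigma,S_Q)$ through its quotient which is Fontaine--Laffaille at $v$.
\end{enumerate}
\end{prop}

\begin{proof}
At any neat level, the cohomology localized at a generic maximal ideal of $\mathcal H_\ell$ lives in degree $n-1$, by \cite[Thm.1.4]{Kos} (see also \cite[Thm.1.1]{CS}). This applies to $\m$, by Lemma \ref{primes}. At neat level outside $Q$, the result of applying $J$ to the cohomology complex is perfect over the $p$-part of $\prod_\ell T(\F_\ell)$. By (\ref{iwahori}) its derived invariants live in one degree, so it is a free module placed in that degree.

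Since $p>n+1$, the group $\bG(\Q)/Z(\Q)\subset\PGL_n(K)$ has no element of order $p$. So the compact groups in (i) and (iii) act on the tower with finite stabilizers of order prime to $p$, and the cohomology has finite injective dimension over them. It is injective over an open subgroup, hence injective. With (\ref{iwahori}) this gives (i) and (iii).

By \cite[\S VII.1]{HT}, each Hecke eigenspace lifting $\m$ in characteristic $0$ has a single Galois constituent $V_x$, of dimension $n$, and local-global compatibility holds at the places above $Q$. The eigenspace is semisimple (compare \cite{FN}). Indeed, by the congruence relation \cite{Wed}, a self-extension of $V_x$ occurring in it is a first order deformation whose trace is constant on the elements with distinct eigenvalues. These elements are Zariski dense in the image, since the Hodge--Tate weights are distinct and $\ad^0\rbar$ is irreducible. So the trace is constant and the extension splits.

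The integral cohomology is torsion free, so it is of the form (ii) by \cite[Prop.5.4]{Sch}, and this passes to the reduction. Fixing the central character fixes the determinant and the twist relating $V$ to the deformation of $\rbar$. Finally, a Fontaine--Laffaille weight is the reduction of a lattice in an algebraic representation, and the corresponding $V_x$ are crystalline with Hodge--Tate weights in an interval of length at most $p-2$. This gives (iv), and the conditions at the other $p$-adic places.
\end{proof}

\subsection{Nilpotent pencils}

We bound the dimension of a variety that will contain the support of $\gr(\pi^\vee)$.

Let $\mathfrak h=M_n(\F_{p^f})\otimes_{\F_p}\overline\F_p\cong M_n(\overline\F_p)^f$, and let $\varphi:\mathfrak h\to\mathfrak h$ be the Frobenius morphism of this $\F_p$-structure. The group $\mathbf H=\GL_n^f$ acts on $\mathfrak h$ by conjugation, and its flag variety $\mathcal B$ has dimension $d$.

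\begin{lem}\label{pencil}
The variety $\mathcal Z$ of those $A\in\mathfrak h$ such that $A+u\varphi(A)$ is nilpotent for all $u\in\overline\F_p$ has dimension at most $d$.
\end{lem}

\begin{proof}
Let $Y$ be the variety of tuples $(A,B,\mathfrak b_0,\mathfrak b_1,\mathfrak b_\infty)$ such that $\Phi=A+uB$ is nilpotent for all $u$, and $A$, $A+B$, $B$ lie in the nilradicals of the Borel subalgebras $\mathfrak b_0,\mathfrak b_1,\mathfrak b_\infty$. The triple $(A,-A-B,B)$ embeds $Y$ in $T^*(\mathcal B^3)$. We first show that $\dim Y\leq3d$, following \cite{La}.

Take a small smooth dense open subset $Y'$ of a component of $Y$. The kernels of the powers of $\Phi$ extend to a flag $\cF$ of subbundles on $Y'\times\mathbb P^1$, and $\Phi$ lies in the nilradical of its stabilizer $\mathfrak p$. We may assume that the relative position of $\cF(i)$ and $\mathfrak b_i$ is constant, for $i=0,1,\infty$. A tangent vector to $Y'$ moves $\cF$ by a section $x$ of $\mathfrak h/\mathfrak p$ over $\mathbb P^1$. Then $\tr(\Phi x)$ is a section of $\cO(1)$, so
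\[
\tr(Ax(0))-\tr((A+B)x(1))+\tr(Bx(\infty))=0.
\]
The orbits of $\mathbf H$ on pairs of flags have smooth stabilizers. Hence the tangent vector moves $\mathfrak b_i$ by a lift of $x(i)$ to $\mathfrak h$, and the left-hand side is the value of the Liouville form. Thus $Y'$ is isotropic, and $\dim Y'\leq3d$.

Now let $\mathcal Z'\subset\mathcal Z$ be a smooth irreducible locally closed subset on which the orbits $O_0$, $O_1$, $O_\infty$ of $A$, $A+\varphi(A)$, $\varphi(A)$ are constant. Note that $\dim O_0=\dim O_\infty$. Since $d\varphi=0$, the map
\[
\mathbf H\times\mathcal Z'\longrightarrow\mathfrak h^2,\qquad(h,A)\longmapsto(hAh^{-1},h\varphi(A)h^{-1})
\]
has a differential of rank at least $\dim\mathcal Z'+\dim O_\infty$. The fibre of $Y$ over a point of its image is a product of three Springer fibres, of dimensions $d-\frac12\dim O_i$. Therefore
\[
\dim\mathcal Z'+\dim O_\infty+3d-\tfrac12(\dim O_0+\dim O_1+\dim O_\infty)\leq3d.
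\]
So $\dim\mathcal Z'\leq\frac12\dim O_1\leq d$.
\end{proof}

\subsection{Growth of Sen weights}

We show that Sen weights grow at most like a logarithm near the boundary of a deformation space.

\begin{lem}\label{sen}
Let $\rho:\Gal(\overline K/K)\to\GL_N(\Z_p\bb{y_1,\dots,y_e})$ be continuous. There is a constant $C_0$ with the following property. If $0<u\leq1$ and $y\in\overline\Q_p^{\,e}$ satisfies $v_p(y_i)\geq u$ for all $i$, then the Sen weights of $\rho_y$ have absolute value at most $C_0/u$.
\end{lem}

\begin{proof}
The ring $\widetilde{\mathbf A}^{(0,1]}$, with the valuation $\val(\sum p^j[x_j])=\inf_j(j+\val x_j)$, satisfies the Tate--Sen conditions with some constants $c_1,c_2,c_3$ \cite[Prop.4.2.1]{BC}. Fix an integer $C_1>c_1+2c_2+2c_3$. Let $\widetilde A$ be the completion of $\widetilde{\mathbf A}^{(0,1]}[y_1,\dots,y_e]$ for the Gauss valuation with $\val(y_i)=C_1$. It satisfies the same conditions, coefficient by coefficient.

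Choose a finite extension $L/K$ such that $L(\mu_{p^\infty})/L$ is a totally ramified $\Z_p$-extension, with generator $\gamma$, and such that $\val(\rho(x)-1)\geq C_1$ for $x\in\Gal(\overline K/L)$. By \cite[Prop.3.2.6]{BC}, $\widetilde A\otimes\rho$ has a basis fixed by $\Gal(\overline K/L(\mu_{p^\infty}))$ in which the matrix $U$ of $\gamma$ satisfies $\val(U-1)\geq c_2+c_3$. Moreover the coefficients of $U$ lie in $\varphi^{-k_1}(\mathbf A_L^{(0,p^{-k_1}]})$ for some $k_1$.

Let $\iota_k=\theta\circ\varphi^{-k}:\widetilde{\mathbf A}^{(0,1]}\to\mathbb C_p$. It is Galois equivariant and $v_p(\iota_k(x))\geq p^{-k}\val(x)$. For $k$ at least some $k_0$, it sends the coefficients of $U$ into $L_k=L(\mu_{p^{k+k_1}})$ \cite[Prop.III.2.1]{CC}. Let $k\geq k_0$ be minimal with $C_1p^{-k}\leq u$, so that $p^k=O(1/u)$. We may then apply $\iota_k$ and specialize at $y$. This descends $\mathbb C_p\otimes\rho_y$ to a free module over $L_k\otimes\Q_p(y)$, on which the matrix of $\gamma$ differs from $1$ by a matrix of valuation at least $(c_2+c_3)p^{-k}$.

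As $\gamma$ lies in wild inertia, $\gamma-1$ raises valuations on $L_k$ by at least $1/e(L_k/\Q_p)$. So there is $c_4>0$, independent of $k$ and $y$, such that the $\Q_p(y)$-linear operator $\gamma-1$ raises valuations on this module by at least $c_4p^{-k}$. Every eigenvalue $\alpha$ of $\gamma$ therefore satisfies
\[
|\log\alpha|\leq\max_{j\geq1}\,j\,p^{-jc_4/p^k}=O(p^k).
\]
The Sen operator is $\log\gamma$ divided by the logarithm of the cyclotomic character at $\gamma$, which proves the lemma.
\end{proof}

\subsection{The Gelfand--Kirillov dimension}

We combine the two previous lemmas.

\begin{prop}\label{GK}
The Gelfand--Kirillov dimension of $\pi$ is at most $d$.
\end{prop}

\begin{proof}
Take a neat level away from $v$ on which $\sigma^v$ is trivial. Let $\cM$ be the completed homology at $v$ in degree $n-1$, with coefficients in $\cO$, localized at $\m$. It is finite free over $\cO\bb{K_1}$, because the other degrees vanish. The framed deformation ring of $\rhobar$ is $\cO\bb{y_1,\dots,y_e}$, by (\ref{unobstructed}). It acts on $\cM$, and $\pi^\vee$ is a quotient of $\cM/(p,y)$.

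Choose an ordered basis $(h_i)$ of the uniform group $K_1$, and put $b_i=h_i-1$ and $\partial_i=\log(1+b_i)$. We identify the dual of $\cO\otimes\mathrm{Lie}(K_1)$ with $M_n(\cO)^f$ by the trace form. Let $P$ be the coefficient of degree $m\geq1$ of the characteristic polynomial on one of the $f$ factors. Let $\Theta$ be the value of $P$ on the Sen operator of the universal deformation. It is an analytic function on the open unit polydisc. The Harish-Chandra isomorphism gives a central element
\[
z=\pm P(\partial)+(\text{terms of degree}<m)
\]
of the enveloping algebra with the following property: $z$ acts by $p^m\Theta(y)$ on an irreducible algebraic representation whenever $y$ comes from an eigenform of that weight.

\medskip\noindent
Step 1: We show that $z=p^m\Theta$ on $\cM_r=D_r\otimes_{\cO\bb{K_1}}\cM$, where $D_r$ is the Banach distribution algebra of $K_1$ of radius $r$ close to $1$ \cite[\S4]{ST}. This is the argument of \cite{DPS1}. The $y_i$ have spectral radius less than $1$ on $\cM_r$, so $z-p^m\Theta$ is a well-defined endomorphism of this free $D_r$-module. For an irreducible algebraic representation $\xi$, the space $\Hom_{D_r}(\cM_r,\xi)$ is classical cohomology. The Hecke algebra acts semisimply on it, so $z-p^m\Theta$ kills it. Hence the matrix entries of $z-p^m\Theta$ vanish on algebraic functions. These are dense in the rigid analytic functions on $K_1$, which include the Mahler polynomials. So the entries are zero.

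\medskip\noindent
Step 2: We filter $\cM$. Let $C_0$ be given by Lemma \ref{sen} for the universal deformation, and fix an integer $C>C_0p^2$. For $k$ large put $\delta=1/(p^k(p-1))$. Give $\Lambda=\cO\bb{K_1}\bb y$ the Gauss valuation $\nu$ with
\[
\nu(p)=1,\qquad\nu(b_i)=\delta,\qquad\nu(y_j)=C\delta.
\]
By \cite[Thm.4.5]{ST}, $\gr\Lambda$ is the commutative polynomial ring on the symbols $\overline p,X_i,Y_j$ of these elements. Write $\cM=\Lambda^a/\cN$, with the quotient filtration. We claim that $\gr\cM=\gr(\cM/p)[\overline p]$ for $k$ large.

Up to scaling, the filtration on $\Lambda/p$ does not depend on $k$. Choose $x_1,\dots,x_l\in\cN$ whose reductions have symbols generating the graded module of the image of $\cN$ in $(\Lambda/p)^a$. For $k$ large, each $x_j$ has the same symbol as its reduction. Any $x\in\cN$ can then be written $\sum\alpha_jx_j+px'$ with $\nu(\alpha_jx_j)\geq\nu(x)$. Here $x'\in\cN$, since $\cM$ has no $p$-torsion. Iterating, we see that the symbols of the $x_j$ generate $\gr\cN$. This proves the claim.

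Thus the completion $\widehat\cM$ of $\cM[1/p]$ has graded module $\gr(\cM/p)[\overline p^{\pm1}]$. For $r=p^{-\delta}$, the map $\cM_r\to\widehat\cM$ is continuous with dense image. So $z-p^m\Theta$ kills $\widehat\cM$, and its symbol kills $\gr\widehat\cM$.

\medskip\noindent
Step 3: We compute this symbol. By the choice of $\delta$, exactly two terms of $\log(1+b_i)$ have minimal valuation, namely $\frac1{p-1}-k$. The symbol of $\partial_i$ is
\[
\overline p^{-k}\big(X_i^{p^k}+\overline p^{-1}X_i^{p^{k+1}}\big).
\]
By Lemma \ref{sen}, the Sen weights have valuation greater than $1-k$ wherever $v_p(y_j)\geq C\delta$ for all $j$. Hence $\nu(\Theta)>m\nu(\partial_i)$. The lower terms of $z$ have coefficients independent of $k$, so they are also negligible for $k$ large. It follows that
\[
P\big(X^{p^k}+\overline p^{-1}X^{p^{k+1}}\big)
\]
kills $\gr(\cM/p)[\overline p^{\pm1}]$. Its coefficients, as a polynomial in $\overline p^{-1}$, therefore kill $\gr(\cM/p)$ and its quotient $\gr(\pi^\vee)$. This holds for every $P$. So $\varphi^k$ maps the support of $\gr(\pi^\vee)$ into $\mathcal Z$, and we conclude by Lemma \ref{pencil}.
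\end{proof}

\subsection{Flatness}

We apply the miracle flatness criterion of Gee and Newton.

\begin{thm}\label{flat}
For $Q$ as in Lemma \ref{primes}, the $R_Q$-module $S_Q$ is injective. The module $\pi^\vee$ is Cohen--Macaulay of dimension $d$ over $\F\bb{K_1/Z_1}$.
\end{thm}

\begin{proof}
We patch the $S_Q^\vee$ as $N$ grows, using (T1) and Proposition \ref{standard}(iii), as in \cite[\S2]{CEGGPS} or \cite{GN}. We get a finite free module $\cM_\infty$ over $\F\bb{\Z_p^q\times K_1/Z_1}$. The action of $\F\bb{\Z_p^q}$ on it factors through an action of $R_\infty=\F\bb{x_1,\dots,x_g}$ commuting with $K_1$. If $\mathfrak a$ is the augmentation ideal of $\F\bb{\Z_p^q}$, then $\cM_\infty/\mathfrak a=S_\emptyset^\vee$, compatibly with a surjection $R_\infty/\mathfrak a\to R_\emptyset$.

The module $\cM_\infty$ is Cohen--Macaulay of dimension $q+f(n^2-1)=g+d$ over $R_\infty\bb{K_1/Z_1}$. Its quotient by $(x_1,\dots,x_g)$ is $\pi^\vee$, of dimension at most $d$. Hence $x_1,\dots,x_g$ is a regular sequence on $\cM_\infty$, the module $\cM_\infty$ is flat over $R_\infty$, and $\pi^\vee$ is Cohen--Macaulay of dimension $d$. These are \cite[Cor.A.29, Prop.A.30]{GN}, with coefficients in $\F$.

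Thus $S_\emptyset^\vee$ is faithfully flat over $R_\infty/\mathfrak a$, which must then equal $R_\emptyset$. So $S_\emptyset^\vee=S_Q^\vee/\mathfrak a_Q$ is topologically free over $R_\emptyset$. Lift a topological basis to a surjection $\prod R_Q\to S_Q^\vee$. Its kernel vanishes modulo the nilpotent ideal $\mathfrak a_Q$, because $S_Q^\vee$ is flat over $\F[\Delta_Q]$. So the kernel is zero.
\end{proof}

We now fix $Q\neq\emptyset$ as in Lemma \ref{primes}, and write $R,S,H,\ft$ for $R_Q,S_Q,H_Q,\ft_Q$. An element $t\in\ft$ is a homomorphism $R\to\F[\varepsilon]$. By Theorem \ref{flat} it gives an exact sequence
\[
0\longrightarrow\pi\longrightarrow\Hom_R(\F[\varepsilon],S)\longrightarrow\pi\longrightarrow0,
\]
whose class we denote by $\kappa(t)\in\Ext^1_G(\pi,\pi)$.

\section{The Lefschetz class}

We define the Lefschetz class and prove a reciprocity law that expresses $\kappa$ through its local components at the bad places (Theorem \ref{reciprocity}).

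\subsection{Definition}

We view cup product with a Chern class as a morphism in an equivariant derived category.

Let $\Gamma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma\cup Q$. The moduli problem extends $\mathcal X_Q$ to a limit of smooth proper schemes over the ring of $(\Sigma\cup Q)$-integers of $F$, with an action of $\bG(\Q_{\Sigma\cup Q})Z(\A^\infty)$. Let $C$ be the equivariant cohomology complex of its base change to the universal pro-\'etale cover of this ring. It is a complex of smooth representations of $\Gamma\times\bG(\Q_{\Sigma\cup Q})Z(\A^\infty)$. Its cohomology groups are the $H^i(\mathcal X_Q)$, by smooth proper base change and \cite[Prop.II.2.9]{Mi}.

The relative canonical bundle is equivariant. Its Chern class, defined by the Kummer sequence, gives a morphism $C\to C(1)[2]$. Apply $J$. By Proposition \ref{standard}(i) we get an element of $\Ext^2$ between $JH^{n-1}(\mathcal X_Q)$ and its twist. Take its component on the direct summand localized at $\m$, and apply $R\Hom_\cU(\sigma^v\otimes\zeta,-)$. By Proposition \ref{standard}(i) again, the result is a class
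\[
c\in\Ext^2_{\Gamma\times G\times T_Q}(H,H(1)).
\]
We will not need any compatibility of $c$ with the spherical Hecke operators.

\subsection{The class at a Taylor--Wiles prime}

We compute the restriction of $c$ to $\Gamma_w$ for $w\mid\ell$ and $\ell\in Q$.

Here $F_w=\Q_\ell$. The Hodge cocharacter defines, through $w$, a Weyl orbit $\Omega_w$ of $n$ minuscule cocharacters of $T$. Modulo the center, they lie in the factor $\GL_n$ of $\bG_{\Q_\ell}$ that belongs to the pair $\{w,w^c\}$. They are the standard cocharacters $e_1^*,\dots,e_n^*$ for one place of this pair, and their inverses for the other.

For $\mu\in\Omega_w$, let $\eta_\mu$ be the sum of the roots $\alpha$ with $\langle\alpha,\mu\rangle=1$. If $\mu=\pm e_j^*$, then $\eta_\mu=\pm(ne_j-\sum_ie_i)$. Consequently
\begin{equation}\label{2n}
\prod_{w\mid\ell}\ \prod_{\mu\in\Omega_w}\mu(\eta_\mu(x))\equiv x^{2n}\mod Z(\Q_\ell),\qquad x\in T(\Q_\ell).
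\end{equation}
The character $\eta_\mu$ is a $1$-cocycle of $\Gamma_w\times T_Q$ with values in $\overline\Q_\ell^\times$ modulo $1$-units. The $1$-units are uniquely $p$-divisible, so the Kummer sequence sends it to a class $[\eta_\mu]\in H^2(\Gamma_w\times T_Q,\F(1))$.

In what follows, $\pm$ denotes a sign that depends only on conventions, and not on $w$ or $\mu$.

\begin{prop}\label{ordinary}
There is a decomposition $V|_{\Gamma_w}=\bigoplus_{\mu\in\Omega_w}V_\mu$, where $V_\mu$ is the character $(\chi\circ\mu\circ\Art_w^{-1})^{\pm1}$. The restriction of $c$ to $\Gamma_w\times G\times T_Q$ is diagonal for this decomposition. On $V_\mu\otimes_RS$ it is cup product with $\pm[\eta_\mu]+\beta_\mu$, for some $\beta_\mu\in H^2(\Gamma_w,\F(1))$.
\end{prop}

\begin{proof}
Let $\pi_{\rm HT}$ be the Hodge--Tate period map at $w$ \cite[Thm.2.1.3]{CS}. It maps the perfectoid space attached to $\mathcal X_Q$ to a flag variety $\mathrm{Fl}\cong\mathbb P^{n-1}$. It is equivariant for $\bG(\Q_\ell)$ and invariant under the groups at other primes. The $T$-fixed points $x_\mu$ of $\mathrm{Fl}$ are indexed by $\Omega_w$. The stabilizer $P_\mu$ of $x_\mu$ has the centralizer of $\mu$ as a Levi subgroup.

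\medskip\noindent
Step 1: We reduce to the ordinary locus. Let $C^{\rm ord}$ be the cohomology complex of $\pi_{\rm HT}^{-1}(\mathrm{Fl}(\Q_\ell))$. The restriction map $C\to C^{\rm ord}$ commutes with cup product with the Chern class. Its fibre is filtered by the contributions of the nonordinary Newton strata. At any level away from $\ell$, the derived $\bG(\Z_\ell)$-invariants of these contributions vanish after localization at a generic maximal ideal of $\mathcal H_\ell$ \cite[Thm.1.1, Thm.7.1]{Kos}. So $JC\to JC^{\rm ord}$ is an isomorphism, by (\ref{iwahori}).

\medskip\noindent
Step 2: We describe one fibre. Let $C_\mu$ be the cohomology complex of $\pi_{\rm HT}^{-1}(x_\mu)$. Its cohomology is that of the ordinary Igusa variety \cite[Thm.4.4.4]{CS}. Inertia acts on it through the Tate module of $\mu_{\ell^\infty}$, and Frobenius acts through the Frobenius isogeny. In other words, the Weil group acts through $(\mu\circ\Art_w^{-1})^{\pm1}$. This is the case of formal height one in \cite[\S IV.2]{HT}.

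By the Kodaira--Spencer isomorphism and \cite[Thm.2.1.3]{CS}, the canonical bundle is, up to a Tate twist, the pullback under $\pi_{\rm HT}$ of the equivariant line bundle whose fibre at $x_\mu$ is $\eta_\mu^{\pm1}$. So it is trivial on $\pi_{\rm HT}^{-1}(x_\mu)$. (In Serre--Tate coordinates a generator is $\bigwedge d\log q_j$.) The group $P_\mu(\Q_\ell)$ acts on a generator by $\eta_\mu^{\pm1}$, the group $\Gamma_w$ by a character with values in $\Z_\ell^\times$, and the groups at other primes trivially. Hence the Chern class acts on $C_\mu$ by cup product with $\pm[\eta_\mu]+\beta_\mu$, where $\beta_\mu$ comes from $\Gamma_w$.

\medskip\noindent
Step 3: We take Jacquet modules. We have $C^{\rm ord}=\Ind_{P_\mu(\Q_\ell)}^{\bG(\Q_\ell)}C_\mu$ for any $\mu$. The Bruhat decomposition gives a functorial filtration of $JC^{\rm ord}$ with graded pieces $J_\mu$, $\mu\in\Omega_w$. The piece $J_\mu$ is obtained from $C_\mu$ by taking coinvariants under a unipotent group and localizing at $\chibar$. These exact functors commute with tensor product by representations of $\Gamma_w\times P_\mu(\Q_\ell)^{\rm ab}$, and so with cup product by classes inflated from that group. Thus the Chern class acts on $J_\mu$ by $\pm[\eta_\mu]+\beta_\mu$.

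The characters $\chibar\circ\mu$ are distinct, by Lemma \ref{primes}(i). By Step 2, the action of the Weil group therefore separates the cohomology groups of the different $J_\mu$. So each $J_\mu$ lives in degree $n-1$ and is a generalized eigenspace of Frobenius in $JH^{n-1}(\mathcal X_Q)$. Since $\ell\equiv1\bmod p$, the group $\Gamma_w$ has a normal subgroup of order prime to $p$ with pro-$p$ quotient. It acts on these eigenspaces by distinct characters and trivially on $\F(1)$, so the off-diagonal components of the Chern class vanish. It remains to localize at $\m$ and apply $R\Hom_\cU(\sigma^v\otimes\zeta,-)$. The description of $V|_{\Gamma_w}$ follows, since $S$ is a faithful $R$-module.
\end{proof}

\subsection{Derived eigenspaces}\label{derived}

We restrict $c$ to a Hecke eigenspace and explain how to pair it with Galois cohomology classes.

Choose a free abelian group $\cA$, with a finite basis $(x_i)$, and a map $\cA\to T_Q$ which is onto modulo the pro-$\ell$ parts of the $T(\Z_\ell)$. Let $\mathsf K$ be the Koszul complex of the elements $x_i-\chibar(x_i)$ of $\F[\cA]$, placed in degrees $\leq0$. For an $\cA$-module $N$ put
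\[
N^\flat=\Hom_{\F[\cA]}(\mathsf K,N)=R\Hom_{\cA}(\chibar,N),
\]
and let $\jmath:H^0(N^\flat)\to N^\flat$ be the inclusion. By (T3) we have $H^0(S^\flat)=\pi$ and $H^0(H^\flat)=\Vbar\otimes\pi$. The cone of $\jmath$ lives in degrees $\geq1$, so
\begin{equation}\label{injective}
\jmath:\Ext^1_G(\pi,\pi)\longrightarrow\Ext^1_G(\pi,S^\flat)\quad\text{is injective.}
\end{equation}

An element $a\in\Hom(\cA,\F)$ defines the self-extension $\chibar(1+\varepsilon a)$ of $\chibar$, and hence a natural morphism $a:N^\flat\to N^\flat[1]$. It is induced by a derivation $\iota_a$ of $\mathsf K$ of degree $1$. Up to sign, it is also induced by cup product with $a$ on $N$. By naturality, the morphism
\[
c:H^\flat\longrightarrow H^\flat(1)[2]
\]
in the derived category of $\Gamma\times G$ commutes with every $a$.

For $t\in\ft$, define $a_t$ by $t\circ\chi=\chibar(1+\varepsilon a_t)$. We also write $t$ for its image in $H^1(\Gamma,\g)=\Ext^1_\Gamma(\Vbar,\Vbar)$. The definition of $\kappa$ and the equality $H=V\otimes_RS$ give
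\begin{equation}\label{KS}
a_t\circ\jmath=\jmath\circ\kappa(t)\ \text{ for }S^\flat,\qquad
a_t\circ\jmath=\jmath\circ(t\otimes1+1\otimes\kappa(t))\ \text{ for }H^\flat.
\end{equation}

As a complex of $\Gamma$-modules, $H^\flat$ need not be isomorphic to $\Vbar\otimes S^\flat$. To deal with this, let $\cK=R\otimes_{\F[\cA]}\mathsf K$. It is a differential graded algebra with $H^0(\cK)=\F$, and its cohomology is finite and killed by $\m_R$. The complex $S^\flat=\Hom_R(\cK,S)$ is a $\cK$-module, and $H^\flat=V\otimes_RS^\flat$. Put
\[
\cE=\Hom_R(V,\Vbar\otimes_\F\cK).
\]
This is a bounded complex of profinite $\Gamma$-modules, with $H^j(\cE)=\g\otimes H^j(\cK)$. The action of $\cK$ gives an equivariant pairing $\cE\otimes H^\flat\to\Vbar\otimes S^\flat$. So if $\Delta$ is $\Gamma$ or some $\Gamma_w$, cup product with a continuous cohomology class $e\in H^j(\Delta,\cE)$ is a morphism
\[
m(e):H^\flat\longrightarrow\Vbar\otimes S^\flat[j]
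\]
in the derived category of $\Delta\times G$. Let $\overline e\in H^j(\Delta,\g)$ be the image of $e$. For $b\in H^*(\Delta,\g)$ and $a\in\Hom(\cA,\F)$ we have
\begin{equation}\label{rules}
m(e)\circ\jmath=\jmath\circ\overline e,\qquad m(be)=b\circ m(e),\qquad[a,m(e)]=\pm m(\iota_ae),
\end{equation}
where the bracket is the graded commutator. The first formula holds because $\m_R$ and $\cK^{<0}$ kill $\pi\subset S^\flat$. The second is associativity of the cup product, and the third is the Leibniz rule.

We will use the K\"unneth formula
\begin{equation}\label{kunneth}
\Ext^*_{\Delta\times G}(\Vbar\otimes N_1,\Vbar\otimes N_2(j))=H^*(\Delta,\g(j))\otimes\Ext^*_G(N_1,N_2)
\end{equation}
for bounded complexes $N_1,N_2$ of $G$-representations. It holds because $H^*(\Delta,\g(j))$ is finite-dimensional.

\subsection{The class at a bad place}

We extract two operators from $c$ at each bad place and compute a commutator.

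Let $w\mid\Sigma$. By (\ref{unobstructed}), $H^j(\Gamma_w,\tau^{\leq-1}\cE)=0$ for $j\geq1$. Hence the identity of $\Vbar$ lifts to a class $1_w\in H^0(\Gamma_w,\cE)$, which we fix. Moreover
\begin{equation}\label{H1}
e=\overline e\cdot1_w\qquad\text{for all }e\in H^1(\Gamma_w,\cE).
\end{equation}
The morphism $\theta_w=m(1_w):H^\flat\to\Vbar\otimes S^\flat$ is the identity on cohomology, so it is an isomorphism. By (\ref{kunneth}) and (\ref{unobstructed}) we can write
\[
\theta_wc\,\theta_w^{-1}=c_w^0+c_w^1,\qquad c_w^j\in H^{2-j}(\Gamma_w,\g(1))\otimes\Ext^j_G(S^\flat,S^\flat).
\]
For $X\in H^0(\Gamma_w,\g)$ and $b\in H^1(\Gamma_w,\g)$ we define
\[
D_w(X)=\inv_w\tr(Xc_w^0)\in\End_G(S^\flat),\qquad
\gamma_w(b)=\inv_w\tr(b\,c_w^1)\in\Ext^1_G(S^\flat,S^\flat).
\]

\begin{lem}\label{commutator}
For $t\in\ft$ with restriction $t_w$ to $\Gamma_w$, we have $[D_w(X),a_t]=\pm\gamma_w([X,t_w])$.
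\end{lem}

\begin{proof}
By (\ref{rules}) and (\ref{H1}), $\theta_wa_t\theta_w^{-1}=b\otimes1+1\otimes a_t$ for some $b\in H^1(\Gamma_w,\g)$. Compose with $\jmath$. Since $\theta_w\jmath=\jmath$, the two formulas (\ref{KS}) give $\jmath b=\jmath t_w$. So $b=t_w$, by (\ref{kunneth}).

Thus $c_w^0+c_w^1$ commutes with $t_w\otimes1+1\otimes a_t$. The component of this relation in $H^2(\Gamma_w,\g(1))\otimes\Ext^1_G(S^\flat,S^\flat)$ is
\[
c_w^0a_t-a_tc_w^0=t_wc_w^1-c_w^1t_w.
\]
Multiply by $X$ and apply $\inv_w\tr$. The trace is graded cyclic and $c_w^1$ has even total degree, so $\tr(Xc_w^1t_w)=\tr(t_wXc_w^1)$. The right-hand side therefore gives $\gamma_w(Xt_w-t_wX)$.
\end{proof}

\subsection{The reciprocity law}

We compare the bad places with the Taylor--Wiles primes.

\begin{thm}\label{reciprocity}
For every $t\in\ft$ we have, in $\Ext^1_G(\pi,S^\flat)$,
\[
\sum_{w\mid\Sigma}\gamma_w(t_w)\circ\jmath=\pm2n\ \jmath\circ\kappa(t).
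\]
\end{thm}

\begin{proof}
The group $\Gamma$ has $p$-cohomological dimension at most $2$, so $H^2(\Gamma,\tau^{\leq-1}\cE)=0$. Hence $t$ lifts to a class $\tilde t\in H^1(\Gamma,\cE)$. Consider
\[
m(\tilde t)\circ c\circ\jmath\in\Ext^3_{\Gamma\times G}(\Vbar\otimes\pi,\Vbar\otimes S^\flat(1)).
\]
Take its K\"unneth component of Galois degree $2$ and apply the trace $\g\to\F$. This gives an element of $H^2(\Gamma,\F(1))\otimes\Ext^1_G(\pi,S^\flat)$. Let $I_w\in\Ext^1_G(\pi,S^\flat)$ be its invariant at $w$. By global class field theory,
\begin{equation}\label{brauer}
\sum_{w\mid\Sigma\cup Q}I_w=0.
\end{equation}
If $w\mid\Sigma$, then $m(\tilde t)$ restricts to $t_w\circ\theta_w$, by (\ref{H1}). So $I_w=\gamma_w(t_w)\circ\jmath$.

Let $w\mid\ell$ with $\ell\in Q$. Let $(a_i)$ be the basis of $\Hom(\cA,\F)$ dual to $(x_i)$, and let $u_{\mu,i}\in H^1(\Gamma_w,\F(1))$ be the Kummer class of $\eta_\mu(x_i)\in\Q_\ell^\times$. On $\Gamma_w\times\cA$ we have
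\[
[\eta_\mu]=\pm\sum_ia_i\cup u_{\mu,i}.
\]
Indeed, both sides are additive in the character, so it is enough to treat a character that factors through $\cA\to\Z$, and for $\Z$ the formula is the definition of the Kummer class. Let $e_\mu$ be the projector onto $V_\mu$. By Proposition \ref{ordinary}, over $\Gamma_w$ we have
\[
c\circ\jmath=\pm\sum_{\mu,i}a_i\circ\jmath\circ(u_{\mu,i}e_\mu)+\sum_\mu\jmath\circ(\beta_\mu e_\mu).
\]
By (\ref{rules}), $m(\tilde t)\jmath=\jmath t$ and $m(\tilde t)a_i\jmath=\pm a_i\jmath t\pm\jmath\,\overline{\iota_{a_i}\tilde t}$. The terms that involve $\beta_\mu$ or $\overline{\iota_{a_i}\tilde t}$ lie in $H^3(\Gamma_w,\g(1))=0$. Putting $t_\mu=\tr(t_we_\mu)\in\Hom(\Gamma_w,\F)$, we are left with
\[
I_w=\pm\sum_{\mu,i}\inv_w(t_\mu\cup u_{\mu,i})\,a_i\circ\jmath
=\pm\sum_\mu(t_\mu\circ\Art_w\circ\eta_\mu)\circ\jmath.
\]
The second equality is local class field theory, and $t_\mu\circ\Art_w\circ\eta_\mu$ is viewed in $\Hom(\cA,\F)$.

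Now $t_\mu$ is the logarithmic derivative of the character $V_\mu$ along $t$. So Proposition \ref{ordinary} gives $t_\mu\circ\Art_w=\pm a_t\circ\mu$. Since $a_t$ vanishes on the center, (\ref{2n}) shows that
\[
\sum_{w\mid Q}I_w=\pm2n\,a_t\circ\jmath=\pm2n\,\jmath\circ\kappa(t).
\]
The theorem follows from (\ref{brauer}).
\end{proof}

\section{The decomposition of $\pi$}

We prove Theorem \ref{A} and Theorem \ref{B}.

\subsection{Endomorphisms of $\pi$}

We define the operators $\nabla_X$.

By Theorem \ref{reciprocity} and (\ref{injective}), $\kappa(t)$ depends only on the restrictions of $t$ to the bad places. (Note that $p\nmid2n$.) For $t\in H^1(K,\ad^0\rhobar)$, choose by (T2) an extension $\dot t\in\ft$ which is trivial at the bad places other than $v,v^c$. Then $\kappa(t)=\kappa(\dot t)$ is well defined and linear in $t$.

\begin{thm}\label{operators}
There is a linear map $X\mapsto\nabla_X$ from $\End_{\Gal(\overline K/K)}(\rhobar)$ to $\End_G(\pi)$ such that $[\nabla_X,\kappa(t)]=\kappa([X,t])$ for all $t\in H^1(K,\ad^0\rhobar)$.
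\end{thm}

\begin{proof}
The group $\Gal(\overline F/F^+)$ acts on $\g$ by Lie algebra automorphisms. Complex conjugation therefore identifies $H^*(\Gamma_v,\g)$ with $H^*(\Gamma_{v^c},\g)$, compatibly with brackets. It sends $\dot t_v$ to $\dot t_{v^c}$, since $\dot t$ is defined over $F^+$. Let $X^c$ be the image of $X$, and put $D=D_v(X)+D_{v^c}(X^c)$. Let $t'=[X,t]$. Lemma \ref{commutator} and Theorem \ref{reciprocity} give
\[
[D,a_{\dot t}]\circ\jmath=\pm\big(\gamma_v(\dot t'_v)+\gamma_{v^c}(\dot t'_{v^c})\big)\circ\jmath=\pm2n\,\jmath\circ\kappa(t').
\]
Let $D_0$ be the endomorphism of $\pi=H^0(S^\flat)$ induced by $D$, so that $D\jmath=\jmath D_0$. By (\ref{KS}), the left-hand side is $\jmath\circ[D_0,\kappa(t)]$. In view of (\ref{injective}), we can take $\nabla_X=\pm D_0/2n$.
\end{proof}

Since $\pi$ is admissible, $\nabla_X$ is locally finite. It has finitely many eigenvalues, as each of them occurs on $\pi^{K_1}$. After enlarging $\F$, we get a decomposition $\pi=\bigoplus_{x\in\F}\pi^{(x)}$ into generalized eigenspaces, which are $G$-stable.

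\begin{cor}\label{shift}
Suppose that $[X,t]=\alpha t$ with $\alpha\in\F$. The component of $\kappa(t)$ in $\Ext^1_G(\pi^{(x)},\pi^{(x')})$ is zero unless $x'=x+\alpha$.
\end{cor}

\begin{proof}
Let $\Pi$ be the extension given by this component. By Theorem \ref{operators}, its pushout by $\nabla_X-\alpha$ equals its pullback by $\nabla_X$. So $\Pi$ has an endomorphism inducing $\nabla_X-\alpha$ on $\pi^{(x')}$ and $\nabla_X$ on $\pi^{(x)}$. It is locally finite, since $\Pi$ is admissible. If $x'-\alpha\neq x$, its generalized eigenspaces split $\Pi$.
\end{proof}

\subsection{Nonzero products}

We show that long products of the classes $\kappa(t)$ do not vanish.

From now on $\rhobar=\bigoplus_{i=1}^s\rhobar_i$, and $\pi$ contains a Fontaine--Laffaille weight $\sigma$. By Proposition \ref{standard}(iv), $\rhobar$ is Fontaine--Laffaille up to twist, with distinct weights at each embedding. The tangent space $H^1_f\subset H^1(K,\ad\rhobar)$ of its Fontaine--Laffaille deformations is the sum of its intersections with the spaces $H^1(K,\Hom(\rhobar_j,\rhobar_i))$.

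For each pair $i\neq j$, choose a basis of a complement to $H^1_f$ in $H^1(K,\Hom(\rhobar_j,\rhobar_i))$. We say that its elements have \emph{type} $(i,j)$. Let $t_1,\dots,t_k$ be all these elements. For a direct summand of $\rhobar$ of dimension $m$, the codimension of $H^1_f$ in the $H^1$ of its adjoint is $fm(m+1)/2$. This follows from (\ref{unobstructed}), the Euler characteristic formula and \cite[Cor.2.4.3]{CHT}. Applying it to $\rhobar_i$, $\rhobar_j$ and $\rhobar_i\oplus\rhobar_j$, we find that
\begin{equation}\label{count}
\text{exactly $fn_in_j$ of the $t_l$ have type $(i,j)$ or $(j,i)$.}
\end{equation}

For $I\subset\{1,\dots,k\}$, let $\kappa_I$ be the Yoneda product of the $\kappa(t_l)$, $l\in I$, in any order. The extensions $\kappa(t)$ have the same central character as $\pi$, and in the rest of the article $\Ext_{K_0}$ is taken with this central character.

\begin{prop}\label{products}
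For every nonzero $\phi\in\Hom_{K_0}(\sigma,\pi)$, the $2^k$ classes $\kappa_I\circ\phi\in\Ext^{|I|}_{K_0}(\sigma,\pi)$ are linearly independent.
\end{prop}

\begin{proof}
Put $N=\Hom_{K_0}(\sigma,S)$. By Proposition \ref{standard}(iii), $\Ext^*_{K_0}(\sigma,S^\flat)=H^*(N^\flat)$. By (\ref{KS}), the image of $\kappa_I\phi$ in this space is $a_I\phi$, where $a_I$ is the product of the $a_{\dot t_l}$, $l\in I$.

The $t_l$ are independent modulo $H^1_f$. So the ideal defining the Fontaine--Laffaille quotient of $R$ contains elements $y_1,\dots,y_k$ with $\dot t_l(y_m)=\delta_{lm}\varepsilon$. They kill $N$, by Proposition \ref{standard}(iv). Let $\widehat P$ be the completion of $\F[\cA]$ at $\chibar$. It is a power series ring, and it surjects onto $R$ by (T3). Lift the $y_m$ to $\widehat P$, where they are part of a regular system of parameters.

A linear form on $N$ that does not vanish on $\phi$ gives a $\widehat P$-linear map $N\to N'=(\widehat P/(y))^\vee$, which sends $\phi$ to a generator of the socle. The Koszul resolution shows that $H^*(N'^\flat)=\Ext^*_{\widehat P}(\widehat P/(y),\F)$ is an exterior algebra on $k$ generators, and that the images of the $a_I\phi$ form a basis of it.
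\end{proof}

\subsection{The main theorem}

We match the weights of the $\kappa_I$ with the set $\cW$ of \S\ref{conj}.

Let $\mathcal G$ be the graph on $\{1,\dots,s\}$ with $fn_in_j$ edges between $i$ and $j$. Define the \emph{weight} of an orientation of $\mathcal G$ to be the element of $\Z^s$ whose $i$-th coordinate is $fn_i(n_i-1)/2$ plus the number of edges pointing to $i$.

\begin{lem}\label{orient}\
\begin{enumerate}
\item The set $\cW$ is the set of weights of orientations of $\mathcal G$.
\item If $\lambda,\lambda'\in\cW$ and $\lambda'-\lambda=e_i-e_j$, there are orientations of weights $\lambda$ and $\lambda'$ that differ in exactly one edge.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may work in characteristic $0$. Let $\theta=(n-1,\dots,1,0)$. Both $\LL$ and $L(\theta)^{\otimes f}$ contain $L(f\theta)$ and have all their weights $\leq f\theta$, so they have the same set of weights (compare \cite[Lemma 2.2.4.1]{BHHMS2}). By Weyl's formula, $L(\theta)^{\otimes f}$ has character $\prod_{a<b}(x_a+x_b)^f$. Now restrict to $Z_M$ and expand.

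(ii) Take orientations $o$ and $o'$ of weights $\lambda$ and $\lambda'$. The edges where they differ contain a path from $i$ to $j$ that is directed for $o$. If $o$ has no edge from $i$ to $j$, this path and an edge from $j$ to $i$ form a directed cycle. Reversing the cycle keeps the weight and creates an edge from $i$ to $j$. So we may assume that $o$ has such an edge, and reversing it gives weight $\lambda'$.
\end{proof}

\begin{thm}\label{main}
Keep the assumptions of \S\ref{setting}. Suppose that $\rhobar=\rhobar_1\oplus\dots\oplus\rhobar_s$, that $\pi$ contains a Fontaine--Laffaille weight $\sigma$, and that $p>fn^2/4$. After a finite extension of $\F$, there is a decomposition $\pi=\pi'\oplus\bigoplus_{\lambda\in\cW}\pi_\lambda$ of $G$-representations with the following properties.
\begin{enumerate}
\item Each $\pi_\lambda$ is nonzero, and $\pi_\lambda^\vee$ is Cohen--Macaulay of dimension $d$.
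\item The dimension of $\Ext^*_{K_0}(\sigma,\pi_\lambda)$ is at least the number of orientations of $\mathcal G$ of weight $\lambda$. When $s=n$, this is the multiplicity of $\lambda$ in $L(\theta)^{\otimes f}$.
\item If $\lambda,\lambda'\in\cW$ differ by a root, then $\Ext^1_G(\pi_\lambda,\pi_{\lambda'})\neq0$ or $\Ext^1_G(\pi_{\lambda'},\pi_\lambda)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Enlarge $\F$ and choose $X_1,\dots,X_s\in\F$ linearly independent over $\F_p$. Let $X$ act on $\rhobar_i$ by $X_i$, and write $\langle\lambda,X\rangle=\sum\lambda_iX_i$. The $i$-th coordinate of an element of $\cW$ lies in an interval of length $fn_i(n-n_i)<p$. So $\lambda\mapsto\langle\lambda,X\rangle$ is injective on $\cW$.

By (\ref{count}) we can identify the $t_l$ with the edges of $\mathcal G$. Orient an edge of type $(i,j)$ from $i$ to $j$. For $I\subset\{1,\dots,k\}$, let $\lambda(I)$ be the weight of the orientation obtained by reversing the edges in $I$. Reversing an edge $t_l$ of type $(i,j)$ adds $e_i-e_j$ to the weight, and $[X,t_l]=(X_i-X_j)t_l$.

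Decompose $\pi=\bigoplus_x\pi^{(x)}$ under $\nabla_X$. Choose $x_0$ for which there is a nonzero $\phi\in\Hom_{K_0}(\sigma,\pi^{(x_0)})$. For $\lambda\in\cW$ put
\[
\pi_\lambda=\pi^{(x_0+\langle\lambda-\lambda(\emptyset),X\rangle)},
\]
and let $\pi'$ be the sum of the remaining generalized eigenspaces. By Corollary \ref{shift},
\[
\kappa_I\circ\phi\in\Ext^{|I|}_{K_0}(\sigma,\pi_{\lambda(I)}).
\]
These classes are linearly independent by Proposition \ref{products}, which proves (ii). By Lemma \ref{orient}(i), every $\pi_\lambda$ is nonzero. Its dual is a direct summand of $\pi^\vee$, so (i) follows from Theorem \ref{flat}.

For (iii), Lemma \ref{orient}(ii) gives $I$ and $l\notin I$ with $\{\lambda,\lambda'\}=\{\lambda(I),\lambda(I\cup\{l\})\}$. Since $\kappa(t_l)\circ\kappa_I\circ\phi\neq0$, the component of $\kappa(t_l)$ in $\Ext^1_G(\pi_{\lambda(I)},\pi_{\lambda(I\cup\{l\})})$ is nonzero.
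\end{proof}

\end{document}
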